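\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\e}{\epsilon}

\title[Unstable Rings]{Nonuniqueness for Generalized SQG Patches and for the Euler Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
 We consider the active scalar equation with velocity
 \[
  u=\nabla^\perp(-\Delta)^{-s}\theta
 \]
 for $1/2<s\le 1$, with no force. For each $s<1$ we find a bounded radial datum with more than one bounded weak solution. When $s<1$ is close to $1$ the datum can be a patch. When $s=1$, which is the Euler equation, we prove nonuniqueness for vorticity that belongs to every $L^p$ with $p<\infty$. The main tool is the second variation on the free boundary of an unstable ring.
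\end{abstract}

\maketitle

\section{Introduction} \label{s:intro}
This paper concerns uniqueness for a family of models of two-dimensional ideal flow,
\begin{equation} \label{e:main}
 \partial_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp G*\theta ,
\end{equation}
where
\[
 G(x)=\frac{1-|x|^{-\alpha}}{2\pi\alpha}\ \text{ for } 0<\alpha<1,\qquad G(x)=\frac{\log|x|}{2\pi}\ \text{ for }\alpha=0 .
\]
Up to a constant factor, $u=\nabla^\perp(-\Delta)^{-s}\theta$ with $s=1-\alpha/2$. For $\alpha=0$ this is the Euler equation and $\theta$ is the vorticity. For $\alpha>0$ it is the generalized surface quasi-geostrophic (SQG) equation.

When $\alpha=0$, Yudovich \cite{Y63} proved that bounded, integrable solutions are unique. He later allowed some unbounded solutions, for example those whose $L^p$ norms grow like $\log p$ \cite{Y95}. It is a long-standing question whether a bound in $L^p$ with $p$ finite is enough. When $\alpha>0$ a bounded $\theta$ has only a H\"older continuous velocity, and the question is already present for bounded data, and even for patches $\theta_0=\chi_D$. Weak solutions exist for all time \cite{R95,CCCGW}, while the uniqueness theorems for patches require a regular boundary \cite{CCG,KYZ}.

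The known negative results either add a force or use very rough solutions. Vishik \cite{V18} (see also \cite{ABC}) proved nonuniqueness for the forced Euler equation in $L^p$ for $2<p<\infty$. Castro, Faraco, Mengual and Solera \cite{CFMS} extended this to the forced SQG family. Without a force, convex integration gives nonuniqueness for SQG in spaces of negative regularity \cite{BSV}, and for Euler with $p$ close to $1$ \cite{BCK}. There is also numerical evidence for the unforced Euler equation \cite{BM}. To the best of our knowledge, no unforced example was known with $\theta$ bounded and $\alpha>0$, or with $p\ge2$ and $\alpha=0$.

Our examples are radial, and they are assembled by means of the following observation.

\begin{proposition} \label{p:scale}
 A radial function is a stationary solution of \eqref{e:main}. If $\theta$ is a solution and $A,\ell>0$, then so is $A\,\theta(x/\ell,A\ell^{-\alpha}t)$.
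\end{proposition}

\begin{proof}
 If $\theta$ is radial, then so is $G*\theta$, and $u$ is tangent to the circles centered at the origin. The second statement holds because $\nabla G$ is homogeneous of degree $-1-\alpha$.
\end{proof}

Thus an unstable ring of radius $\ell$ and height $A$ breaks up in a time of order $\ell^\alpha/A$. We nest infinitely many rings for which these times are summable. We then show that a disturbance can pass from each ring to the next larger one, starting from the origin at time zero. This produces a nonradial solution, in addition to the stationary one, in three settings.

Our first main result, Theorem \ref{t:bounded}, gives a bounded and compactly supported datum with this property for every $0<\alpha<1$. Our second, Theorem \ref{t:patch}, shows that for all small $\alpha>0$ one may take the patch
\[
 \theta_0=\chi_D,\qquad D=\bigcup_{k\ge0}\lambda^{-k}\{1/\sqrt3<|x|<1\}
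\]
with a suitable $\lambda>1$. Our third, Theorem \ref{t:euler}, treats the Euler equation. There the initial vorticity is nonnegative and is at most $C\log(1/|x|)\,(\log\log(1/|x|))^2$ near the origin, so that it lies in every $L^p$ with $p<\infty$. All of these solutions conserve energy. We do not treat the SQG equation $\alpha=1$, and for $\alpha>0$ we do not show that the nonradial solution issuing from a patch remains a patch.

One step has a parallel in the work of Allen and Smit Vega Garcia \cite{AS}, who study the unstable obstacle problem of \cite{MW} for $(-\Delta)^s$. For $s>1/2$ they use a second variation carried by the free boundary to show that a symmetric solution is unstable at every scale, and they reduce the decisive sign to an inequality for the Beta function. Stationary and rotating patches solve free boundary problems of this kind (see \cite{WZZ}). We compute the analogous second variation for a ring, in the same range of $s$. An inequality for the Beta function lets us choose the ring so that the second variation is positive on all threefold symmetric modes but one, and so that this mode is unstable. The growing mode then controls every small perturbation, even for weak solutions.

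Several other ingredients have precedents. The instability of an annulus is classical for $\alpha=0$ \cite{MT}, and the linearization for $\alpha>0$ appears in \cite{HHH}. The use of conserved quantities follows \cite{WP,GSS}. Deducing nonuniqueness from instability is the program of \cite{JS,V18}. Data with infinitely many separated scales are used in \cite{CM}, and a transfer from small scales to large ones yields nonuniqueness for the Navier--Stokes equations in \cite{CP}.

The main difficulty is that we know almost nothing about a ring after it has broken up. Its remains could cancel the disturbance that it has already given to the next ring. We prevent this by making consecutive rings almost resonant. If the ratio $\mu$ of their growth rates is close to $1$, then the disturbance transferred during the linear stage carries a factor $1/(\mu-1)$, while the effect of the remains stays bounded.

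The paper is arranged as follows.
\begin{itemize}
 \item Subsection \ref{s:not} fixes the notation.
 \item Section \ref{s:pre} contains basic facts on weak solutions and on the kernel.
 \item Section \ref{s:second} treats the second variation of a ring.
 \item In Section \ref{s:rings} we find unstable rings and describe their motion in an external flow.
 \item In Section \ref{s:cascade} we pass the instability from one ring to the next.
 \item In Section \ref{s:nonunique} we prove the main theorems and list some questions.
\end{itemize}

\subsection{Notation} \label{s:not}
We identify $\R^2$ with $\mathbb C$, and $0\le\alpha<1$ throughout.
\begin{itemize}
 \item $\beta:=(1-\alpha)/2$.
 \item $x=re^{i\phi}$ and $\varrho:=r^2/2$, so that $dx=d\varrho\,d\phi$.
 \item $x^\perp:=(-x_2,x_1)$, and $u_r$ is the radial component of $u$.
 \item $B_R:=\{|x|<R\}$.
 \item A function is \emph{symmetric} if it is invariant under rotation by $2\pi/3$.
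 \item $\widehat\psi(r):=\frac1{2\pi}\int_0^{2\pi}\psi(re^{i\phi})e^{-3i\phi}\,d\phi$.
\end{itemize}

\section{Preliminaries} \label{s:pre}
We begin with the notion of solution. Let $u$ be bounded, continuous and divergence free. A weakly continuous family $f(t)$ is \emph{transported} by $u$ if $\partial_tf+\operatorname{div}(uf)=0$ in distributions. A \emph{weak solution} of \eqref{e:main} is a weakly continuous map $t\mapsto\theta(t)\in L^p$, for some $p>2/(1-\alpha)$, which has bounded support on bounded time intervals and is transported by $\nabla^\perp G*\theta$. This velocity is continuous because $\nabla G\in L^{p'}_{loc}$.

If such a function $\Theta$ is transported by any $u$ as above, then mollifying $G$ and passing to the limit gives
\begin{equation} \label{e:energy}
 \frac d{dt}\,\frac12\int\Theta\,G*\Theta=\int\Theta\,u\cdot\nabla G*\Theta .
\end{equation}
In particular every weak solution conserves the energy $\int\theta\,G*\theta$. Splitting the convolution at the distance $\|g\|_{L^1}^{1/2}$ gives
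\begin{equation} \label{e:sup}
 \|\nabla G*g\|_{L^\infty}\le C\|g\|_{L^1}^{\beta}\qquad\text{if } |g|\le2 .
\end{equation}

\begin{proposition} \label{p:exist}
 Let $E_1,\dots,E_n$ be bounded symmetric sets and let $c_1,\dots,c_n\in\R$. There are symmetric functions $0\le f_l\le1$, defined for $t\ge0$, such that $f_l(0)=\chi_{E_l}$ and each $f_l$ is transported by the velocity of $\theta=\sum c_lf_l$. Furthermore, $\int f_l=|E_l|$, $\|\theta(t)\|_{L^p}\le\|\theta(0)\|_{L^p}$ for $1\le p\le\infty$, and $f_l\le f_{l'}$ whenever $E_l\subset E_{l'}$.
\end{proposition}

\begin{proof}
 Replace $G$ by a radial mollification. Picard iteration then gives a global, area preserving flow which commutes with the rotation by $2\pi/3$, and all of the assertions hold. By \eqref{e:sup} the velocities are uniformly bounded. Hence the supports grow at most linearly, and the $f_l$ are equicontinuous in time for the weak-$*$ topology. Along a subsequence the $f_l$ converge in this topology, locally uniformly in time. Since $\nabla G\in L^1_{loc}$, the velocities converge locally uniformly, and the assertions pass to the limit.
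\end{proof}

\begin{lemma} \label{l:support}
 Let $f\ge0$ be bounded and transported by $u$. Let $\rho(t)$ be the largest, or the smallest, value of $|x|$ on the support of $f(t)$. As long as $0<\rho<\infty$, this function is Lipschitz and $|\dot\rho|\le\max_{|x|=\rho}|u_r|$ almost everywhere.
\end{lemma}

\begin{proof}
 Consider the largest value. Let $H$ be smooth and nondecreasing, zero on $(-\infty,0]$, positive on $(0,\infty)$, and constant outside a short interval. Test the equation with $H(r-\rho(t_0)-V|t-t_0|)$. This gives $\rho(t)\le\rho(t_0)+V|t-t_0|$ for all $t$ if $V=\|u\|_{L^\infty}$. It gives the same for $t$ near $t_0$ if $V>\max_{|x|=\rho(t_0)}|u_r(t_0)|$. The smallest value is handled in the same way.
\end{proof}

\subsection{The Kernel}
For $n\ge1$ define
\[
 \gamma_n(r,r'):=-\int_0^{2\pi}G(r-r'e^{i\phi})\cos n\phi\,d\phi .
\]
This function is symmetric in $(r,r')$ and homogeneous of degree $-\alpha$. Multiplying the binomial series of $(1-te^{\pm i\phi})^{-\alpha/2}$ we obtain, for $0\le t\le1$,
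\begin{equation} \label{e:series}
 \gamma_n(t,1)=\sum_{m\ge0}p_{n,m}t^{n+2m},\qquad
 p_{n,m}=\frac1\alpha\,\frac{(\alpha/2)_{m+n}\,(\alpha/2)_m}{(m+n)!\,m!} .
\end{equation}
Here $(\cdot)_m$ is the rising factorial. For $\alpha=0$ we take the limit, so that $p_{n,0}=1/(2n)$ and $p_{n,m}=0$ for $m\ge1$. In all cases $p_{1,0}=1/2$ and
\begin{equation} \label{e:ratio}
 p_{n+1,m}=\frac{m+n+\alpha/2}{m+n+1}\,p_{n,m}.
\end{equation}
Thus $\gamma_n$ is positive and decreases with $n$. We also note that
\begin{equation} \label{e:third}
 \widehat{G*g}(r)=-\frac1{2\pi}\int\gamma_3(r,|y|)\,e^{-3i\arg y}g(y)\,dy ,
\end{equation}
and that, by the divergence theorem, the disk $B_{r'}$ induces the angular velocity $(r'/r)\gamma_1(r,r')$ at the radius $r$.

Fix $0<b<1$ and let $\A:=\{b/2\le|x|\le2\}$. For $|x|\le4$ we have $|G(x)|\le C|x|^{\beta-1}$ and $|\nabla G(x)|\le C|x|^{\beta-2}$. Let $x,y\in\A$ have arguments which differ by $\phi\in[-\pi,\pi]$, and let $x^*,y^*\in\A$ be obtained by moving them radially by at most $h$. Then
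\begin{equation} \label{e:kernel}
 |G(x-y)-G(x^*-y^*)|\le C\min\{|\phi|^{\beta-1},\,h|\phi|^{\beta-2}\}.
\end{equation}
The integral of the right side in $\phi$ is at most $Ch^\beta$. In particular $\gamma_n$ is $C^\beta$ on $[b/2,2]^2$.

The next lemma describes the flow far from its source. We write $G*g$ as the sum of its angular mean and a remainder $\Pi$, and we let $\xi(r)$ be the angular velocity generated by the mean.

\begin{lemma} \label{l:far}
 Let $g$ be symmetric and integrable.
 \begin{enumerate}
 \item If $g$ is supported in $\overline{B_R}$ with $R\le b/4$, then on $\A$ we have $\|\xi\|_{C^1}\le C\|g\|_{L^1}$ and $|\nabla\Pi|\le CR^3\|g\|_{L^1}$.
 \item If $g$ is supported in $\{3b/4\le r\le2\}$, then in $B_{b/2}$ we have $|\xi|\le C\|g\|_{L^1}$, $|\xi'|\le Cr\|g\|_{L^1}$ and $|\nabla\Pi|\le Cr^2\|g\|_{L^1}$.
 \end{enumerate}
\end{lemma}

\begin{proof}
 A symmetric polynomial of degree at most two is radial. In the first case, $g$ and its angular mean therefore have the same moments up to order two, and we expand $G(x-y)$ in $y$. In the second case, each derivative of $G*g$ is bounded by $C\|g\|_{L^1}$ in $B_{b/2}$. The angular mean is a smooth radial function, and $\Pi$ vanishes to third order at the origin.
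\end{proof}

\section{The Second Variation} \label{s:second}
We now introduce the rings. Let $0<b<1$ and $0<\kappa\le1$, and set
\[
 r_1=b,\quad r_2=1,\quad c_1=-\kappa,\quad c_2=1,\qquad
 \bar\theta:=c_1\chi_{B_{r_1}}+c_2\chi_{B_{r_2}} .
\]
The angular velocity of $\bar\theta$ is
\[
 \bar\omega(r)=\sum_lc_l\frac{r_l}{r}\gamma_1(r,r_l).
\]
It is $C^\beta$ on $[b/2,2]$. By \eqref{e:series} it is smooth and even on $[-b/2,b/2]$, and its value at the center is
\begin{equation} \label{e:center}
 \omega_c:=\bar\omega(0)=\tfrac12(1-\kappa b^{-\alpha}).
\end{equation}
Write $\omega_l=\bar\omega(r_l)$, $\gamma_n^{ll'}=\gamma_n(r_l,r_{l'})$, and
\[
 D_n:=\omega_2-\omega_1-\kappa\gamma_n^{11}-\gamma_n^{22}.
\]
We call the triple $(\alpha,b,\kappa)$ \emph{admissible} if
\begin{equation} \label{e:admissible}
 |D_3|<2\sqrt\kappa\,\gamma_3^{12}\qquad\text{and}\qquad D_6>2\sqrt\kappa\,\gamma_6^{12}.
\end{equation}
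This is an open condition. From now on we fix a compact set $\mathcal P$ of admissible triples. The constants $C$ and $c$, as well as $h_0$ and $C_0$ below, depend only on $\mathcal P$.

A \emph{perturbed ring} is a pair of symmetric functions $0\le f_1,f_2\le1$ with $\int f_l=\pi r_l^2$. We set
\[
 g_l:=f_l-\chi_{B_{r_l}},\qquad w:=\sum c_lg_l,\qquad \Theta:=\bar\theta+w .
\]
Its \emph{width} $h$ is the least number such that each $g_l$ is supported in $\{|r-r_l|\le h\}$. We only consider $h\le h_0$, where $h_0\le\frac14\min\{b,1-b\}$ will be chosen below. With $\varrho_l=r_l^2/2$, define
\[
 \N_l^2:=\int(\varrho-\varrho_l)g_l\,dx,\qquad \N^2:=\N_1^2+\N_2^2,\qquad
 \eta_l(\phi):=\int g_l\,d\varrho .
\]
The function $\eta_l$ measures the displacement of the free boundary. We denote by $z=(z_1,z_2)\in\mathbb C^2$ the third Fourier coefficients,
\[
 z_l:=\frac1{2\pi}\int g_l\,e^{-3i\phi}\,dx .
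\]
Notice that $g_l$ has the sign of $\varrho-\varrho_l$ and that $|g_l|\le1$. On each ray, therefore,
\[
 \int(\varrho-\varrho_l)g_l\,d\varrho\ \ge\ \frac12\Big(\int g_l^+\,d\varrho\Big)^2+\frac12\Big(\int g_l^-\,d\varrho\Big)^2 .
\]
It follows that
\begin{equation} \label{e:bath}
 \N_l^2\ge\frac12\int_0^{2\pi}\eta_l^2\,d\phi,\qquad
 \int_0^{2\pi}\Big(\int|g_l|\,d\varrho\Big)^2d\phi\le4\N_l^2 .
\end{equation}
Using \eqref{e:sup}, H\"older's inequality, and Young's inequality in the angle, we deduce
\begin{equation} \label{e:small}
\begin{gathered}
 |z|+\|g_l\|_{L^1}\le C\N,\qquad \|\nabla G*w\|_{L^\infty}\le C\N^\beta,\\
 \int|r-r_l|^\beta|g_l|\le C\N^{1+\beta},\qquad
 \iint\frac{|w(x)||w(y)|}{|x-y|^{\alpha}}\,dx\,dy\le C\N^2 .
\end{gathered}
\end{equation}

Let $\Omega:=\frac12(\omega_1+\kappa\gamma_6^{11}+\omega_2-\gamma_6^{22})$. The energy of $\Theta$ in the frame rotating with speed $\Omega$, relative to that of $\bar\theta$, is
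\[
 \H:=\frac12\int\big(\Theta\,G*\Theta-\bar\theta\,G*\bar\theta\big)-\Omega\int\varrho\,w
 =\int(G*\bar\theta-\Omega\varrho)\,w+\frac12\int w\,G*w .
\]
To leading order, $\H$ is the following quadratic form on the free boundary:
\begin{equation} \label{e:2ndvar}
 \frac12\sum_ld_l\int\eta_l^2\,d\phi+\frac12\sum_{l,l'}c_lc_{l'}\iint G(r_le^{i\phi}-r_{l'}e^{i\phi'})\,\eta_l(\phi)\eta_{l'}(\phi')\,d\phi\,d\phi',
\end{equation}
where $d_l:=c_l(\omega_l-\Omega)$. This is the counterpart of the second variation in \cite{AS}, written in terms of the displacement.

\begin{proposition} \label{p:coercive}
 There is $h_0>0$ such that every perturbed ring with $h\le h_0$ satisfies
 \[
  |\H|\le C\N^2\qquad\text{and}\qquad c\N^2\le\H+C|z|^2 .
 \]
\end{proposition}

\begin{proof}
 We have $\partial_\varrho(G*\bar\theta-\Omega\varrho)=\bar\omega-\Omega$ and $\int g_l=0$. Hence
 \[
  \int(G*\bar\theta-\Omega\varrho)\,w=\sum d_l\N_l^2+O(h^\beta\N^2).
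 \]
 By \eqref{e:kernel}, \eqref{e:bath} and Young's inequality, $\frac12\int w\,G*w$ differs from the second term of \eqref{e:2ndvar} by $O(h^\beta\N^2)$. Let $\eta_{l,n}$ be the Fourier coefficients of $\eta_l$. They vanish unless $n$ is a nonzero multiple of $3$, and $\eta_{l,3}=z_l$. Thus
 \begin{equation} \label{e:fourier}
  \H=\sum_ld_l\N_l^2-\pi\sum_{n\neq0}\sum_{l,l'}c_lc_{l'}\gamma_{|n|}^{ll'}\,\eta_{l,n}\overline{\eta_{l',n}}+O(h^\beta\N^2).
 \end{equation}
 This proves the first inequality.

 Our choice of $\Omega$ gives $d_1-\kappa^2\gamma_6^{11}=\kappa D_6/2$ and $d_2-\gamma_6^{22}=D_6/2$. By the second condition in \eqref{e:admissible}, the $d_l$ are positive and
 \[
  \sum_{l,l'}|c_lc_{l'}|\,\gamma_6^{ll'}y_ly_{l'}\le(1-c)\sum_ld_ly_l^2\qquad\text{for all }y\in\R^2 .
 \]
 Since $0<\gamma_n\le\gamma_6$ for $n\ge6$, the terms of the double sum in \eqref{e:fourier} with $|n|\ge6$ contribute in absolute value at most
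 \[
  (1-c)\sum_l\frac{d_l}2\int\eta_l^2\,d\phi\le(1-c)\sum_ld_l\N_l^2 .
 \]
 The terms with $n=\pm3$ contribute at most $C|z|^2$. It remains to take $h_0$ small.
\end{proof}

\section{Unstable Rings} \label{s:rings}
We first show that admissible rings exist for each $\alpha$. The numerical input is Lemma \ref{l:beta}, which is proved at the end of the paper.

\begin{lemma} \label{l:admissible}
 For each $0\le\alpha<1$ there is $b\in(0,1)$ such that $(\alpha,b,b^\alpha)$ is admissible. For this triple $\omega_c=0$. When $\alpha=0$ we may take $b=1/\sqrt3$.
\end{lemma}

\begin{proof}
 Let $\kappa=b^\alpha$, so that $\omega_c=0$ by \eqref{e:center}. Write $\gamma_n^*=\gamma_n(1,1)$. By homogeneity $\kappa\gamma_n^{11}=\gamma_n^*$, and
 \[
  D_n=2(\gamma_1^*-\gamma_n^*)-(1+b^{2+\alpha})\frac{\gamma_1(b,1)}{b}.
 \]
 As $b\to0$ we have $D_3\to2(\gamma_1^*-\gamma_3^*)-\frac12$, which is positive by Lemma \ref{l:beta}. As $b\to1$ we have $D_3\to-2\gamma_3^*<0$. Choose $b$ so that $D_3=0$. The first condition in \eqref{e:admissible} then holds. For $\alpha=0$ we have $D_3=\frac23-\frac12(1+b^2)$, and so $b=1/\sqrt3$.

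 Since $\gamma_1(b,1)\ge b/2$, Lemma \ref{l:beta} also gives $1+b^3\le4(\gamma_1^*-\gamma_3^*)<3/2$. Hence $b^6<1/4<3/11$ and $b^2<11/13$. By induction on $m$,
 \[
  b^{6+2m}<\frac3{2m+11}\qquad\text{for all } m\ge0 .
 \]
 On the other hand, \eqref{e:ratio} gives $p_{3,m}\ge(1+\frac1{2m+11})^3p_{6,m}$. Therefore
 \[
  \frac{D_6}2=\gamma_3^*-\gamma_6^*\ge\sum_m\frac{3\,p_{6,m}}{2m+11}>\sum_mp_{6,m}b^{6+2m}=\gamma_6^{12},
 \]
 which implies the second condition.
\end{proof}

The linearized motion of $z$ is $\dot z=-3iLz$, where $L_{ll'}=\omega_l\delta_{ll'}-\gamma_3^{ll'}c_{l'}$. The characteristic polynomial of the real matrix $L$ has discriminant
\[
 D_3^2-4\kappa(\gamma_3^{12})^2<0 .
\]
Hence there is a unit vector $\mathbf e\in\mathbb C^2$ such that $\mathbf e,\bar{\mathbf e}$ form a basis and
\[
 -3iL\mathbf e=\Lambda\mathbf e,\qquad -3iL\bar{\mathbf e}=-\bar\Lambda\bar{\mathbf e},\qquad \sigma:=\operatorname{Re}\Lambda\ge c .
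\]
We write $z=a\,\mathbf e+a^-\bar{\mathbf e}$ and define
\[
 S:=(|a^-|^2+|\H|)^{1/2},\qquad Y:=(|a|^2+S^2)^{1/2}.
\]
Proposition \ref{p:coercive} says that, for $h\le h_0$,
\begin{equation} \label{e:equiv}
 \N\le C_0(|a|+S)\qquad\text{and}\qquad Y\le C\N .
\end{equation}
The next proposition shows that $a$ is the only quantity that grows.

\begin{proposition} \label{p:ode}
 Let a perturbed ring with $h\le h_0$ be transported by $\nabla^\perp G*\Theta+v$, where $v$ is bounded, continuous and divergence free. Suppose that on $\A$
 \[
  v=\big(\varpi(t)+\xi(r,t)\big)x^\perp+\nabla^\perp\Pi,\qquad \|\xi\|_{C^1}\le\zeta,\qquad|\nabla\Pi|\le F(t)\le1 .
 \]
 Let $\mathfrak f$ be the coefficient of $\mathbf e$ in the vector $-3i(\widehat\Pi(r_1),\widehat\Pi(r_2))$, so that $|\mathfrak f|\le CF$. Then
 \begin{align}
  |\dot a-(\Lambda-3i\varpi)a-\mathfrak f|&\le C(\zeta+\N^\beta+F)\N, \label{e:a}\\
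  \tfrac{d}{dt}S^2&\le C(\zeta+\N^\beta)\N^2+CF\N, \label{e:S}\\
  \dot Y&\le(\sigma+C\zeta+C\N^\beta)Y+CF, \label{e:Y}\\
  |\dot h|&\le C\N^\beta+F, \label{e:h}
 \end{align}
 where the inequalities are understood after integration in time.
\end{proposition}

\begin{proof}
 Let $u$ be the full velocity. For a $C^1$ function $\varphi$, the transport equation and the divergence theorem give
 \begin{equation} \label{e:test}
  \frac d{dt}\int\varphi g_l=\int f_l\,u\cdot\nabla\varphi=\int g_l\,u\cdot\nabla\varphi+\int_{\partial B_{r_l}}\varphi\,u_r .
 \end{equation}
 The last expression involves only the values of $u$ and $\varphi$ on $\A$.

 Take $\varphi=e^{-3i\phi}/(2\pi)$ on $\A$. On the support of $g_l$, the angular velocity of $u$ is
 \[
  \omega_l+\varpi+O(|r-r_l|^\beta+\N^\beta+\zeta+F).
 \]
 By \eqref{e:small}, the first term on the right of \eqref{e:test} is $-3i(\omega_l+\varpi)z_l$, up to an error bounded by the right side of \eqref{e:a}. The boundary term equals $-3i(\widehat{G*w}+\widehat\Pi)(r_l)$. By \eqref{e:third}, \eqref{e:small} and the H\"older continuity of $\gamma_3$,
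 \[
  \widehat{G*w}(r_l)=-\sum_{l'}\gamma_3^{ll'}c_{l'}z_{l'}+O(\N^{1+\beta}).
 \]
 This proves \eqref{e:a}, together with the same inequality for $a^-$ with $-\bar\Lambda$ in place of $\Lambda$.

 Next let $\Phi=G*\Theta-\Omega\varrho$. By \eqref{e:energy} and \eqref{e:test},
 \[
  \dot\H=\int\Theta\,u\cdot\nabla\Phi=\int w\,u\cdot\nabla\Phi+\sum_lc_l\int_{\partial B_{r_l}}\Phi\,u_r .
 \]
 We treat the four parts of $u$ separately. For $\nabla^\perp G*\Theta$ and for $\varpi x^\perp$ the middle expression vanishes, because $\nabla G$ is odd and parallel to $x$. For $V=\xi x^\perp$ the boundary terms vanish, and so does the contribution of the radial part of $\Phi$. What is left is
 \[
  \int w\,V\cdot\nabla G*w=\frac12\iint(V(x)-V(y))\cdot\nabla G(x-y)\,w(x)w(y)\,dx\,dy ,
 \]
 which is $O(\zeta\N^2)$ by \eqref{e:small}. For $\nabla^\perp\Pi$ the first term is $O(F\N)$. In the boundary terms we may replace $\Phi$ by $G*w$, since the flux through each circle is zero. These terms are then $O(F\|w\|_{L^1})$, because $G$ is uniformly integrable on the circles. Thus
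 \[
  |\dot\H|\le C\zeta\N^2+CF\N .
 \]
 Together with the inequality for $a^-$, this gives \eqref{e:S}. Then \eqref{e:Y} follows from \eqref{e:a}, \eqref{e:S} and \eqref{e:equiv}. Finally, \eqref{e:h} follows from Lemma \ref{l:support} applied to $f_l$ and $1-f_l$, since $|u_r|\le C\N^\beta+F$ on $\A$.
\end{proof}

We also need to know that a small ring acts on the growing mode of a larger one.

\begin{lemma} \label{l:coupling}
 There is a constant $\Xi$ with $c\le|\Xi|\le C$ for which the following holds. Let $w,a,S,\N$ belong to a perturbed ring with $h\le h_0$, and let $\lambda\ge8/b$ and $\mu>0$. Then the coefficient $\mathfrak f$ generated by the source $\mu\lambda^{-\alpha}w(\lambda x)$ satisfies
 \[
  |\mathfrak f-\e\,\Xi a|\le C\e\,(S+\N^2+\lambda^{-2}\N),\qquad \e:=\mu\lambda^{-5-\alpha}.
 \]
\end{lemma}

\begin{proof}
 By \eqref{e:third} and \eqref{e:series},
 \[
  \widehat\Pi(r_l)=-\e\,p_{3,0}\,r_l^{-3-\alpha}\Big(\sum_{l'}c_{l'}r_{l'}^3z_{l'}+O(\N^2+\lambda^{-2}\N)\Big).
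 \]
 The sum equals $qa+\bar qa^-$, where $q=\sum c_lr_l^3\mathbf e_l$. Here $q\ne0$, since otherwise a nonzero functional would annihilate both $\mathbf e$ and $\bar{\mathbf e}$. The real vector $(r_1^{-3-\alpha},r_2^{-3-\alpha})$ equals $q'\mathbf e+\bar q'\bar{\mathbf e}$ with $q'\neq0$. We take $\Xi=3ip_{3,0}qq'$, and the uniform bounds follow from the compactness of $\mathcal P$.
\end{proof}

\section{The Cascade} \label{s:cascade}
We now put the rings together. Let $1<\mu\le3/2$, and let $(\lambda_k)_{k\ge0}$ satisfy
\begin{equation} \label{e:lambda}
 \lambda_*\le\lambda_k\le\lambda_{k+1}\le\lambda_k^2
\end{equation}
for a large constant $\lambda_*$. Set $\ell_0=1$ and
\[
 \ell_k:=\frac{1}{\lambda_1\cdots\lambda_k},\qquad A_k:=\mu^k\ell_k^\alpha,\qquad\e_k:=\mu\lambda_k^{-5-\alpha}.
\]
The \emph{units of level $k$} are $\ell_k$ for length, $\mu^{-k}$ for time and $A_k$ for $\theta$. By Proposition \ref{p:scale}, equation \eqref{e:main} is the same in all of these units.

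Fix $N$, and consider a solution from Proposition \ref{p:exist} of the form
\begin{equation} \label{e:sum}
 \theta(x,t)=\sum_{k=0}^NA_k\Theta_k(x/\ell_k,t),
\end{equation}
where each $\Theta_k$ comes from a perturbed ring. We refer to this ring as level $k$, and we denote its quantities by $a_k,S_k,Y_k,\N_k,h_k$. Given constants $K$ and $M$, we say that the solution is \emph{in state $k$} at a given time if
\begin{enumerate}
 \item[(a)] $|a_k|\ge K\e_{k+1}$;
 \item[(b)] $Y_j\le M^{k+1-j}\e_{j+1}\cdots\e_{k+1}$ and $h_j\le2^{j-k-1}h_0$ for $0\le j\le k$;
 \item[(c)] the functions of all levels $j>k$ are supported in $\overline{B_{2\ell_{k+1}}}$, in the original units.
\end{enumerate}
Nothing else is assumed about the levels $j>k$.

\begin{proposition} \label{p:step}
 There are constants $K,\delta,\mu,M,\lambda_*$, depending only on $\mathcal P$, with the following property. Assume that $|\omega_c|\le\mu-1$ and that the solution is in state $k$ at some time. Then after a further time of at most $C\mu^{-k}\log\lambda_{k+1}$ we have that
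 \begin{enumerate}
 \item $|a_k|\ge\delta/2$, and $h_j\le h_0$ for all $j\le k$;
 \item the levels $j>k$ are supported in $B_{b\ell_k/4}$;
 \item the solution is in state $k-1$, provided that $k\ge1$.
 \end{enumerate}
 The constant $M$ may be taken larger than any prescribed multiple of $K$.
\end{proposition}

\begin{proof}
 The constants are chosen in the following order: a small $\nu>0$; then $K$ large and $\delta\le\nu$ small; then $\mu$ close to $1$; then $M$; and finally $\lambda_*$. The constants $C$ and $c$ depend on none of these. We write $o(1)$ for a quantity that tends to zero as $\lambda_*\to\infty$, uniformly in $k$, $N$ and time, when the other constants are fixed.

 We use the units of level $k$, and we let $\tau$ be the time elapsed since state $k$. Put $\e=\e_{k+1}$ and $\sigma'=\sigma/\sqrt\mu$, and define
 \[
  Z(\tau):=|a_k(0)|e^{\sigma\tau},\qquad W(\tau):=e^{-\sigma'(T-\tau)},\qquad P_j:=M^{k-j}\e_{j+1}\cdots\e_k ,
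 \]
 where $P_k=1$ and $T$ is determined by $Z(T)=\delta$. We will prove the conclusions at $\tau=T$. Since $K\e\le Z(0)\le M\e$, we have $e^{\sigma T}\le1/\e$ and
 \[
  1/T=o(1),\qquad T\le C\log\lambda_{k+1}\le C\log\lambda_k .
 \]
 Using also $\e\ge\e_k^2/\mu$ and $1-\mu^{-1/2}\le1/4$, we find on $[0,T]$ that
 \begin{equation} \label{e:facts}
  Z\le\delta W,\qquad \e(1+\tau)^3\le C\e\, e^{\sigma'\tau}=o(1)W,\qquad \e_kW\le C\delta^{-1}\e_k^{1/2}Z .
 \end{equation}

 Let $R(\tau)$ be the radius of the smallest closed ball about the origin which contains the supports of the levels $j>k$, with $R=0$ if $k=N$. Consider the inequalities
 \begin{equation} \label{e:boot}
 \begin{gathered}
  \N_k\le3C_0(Z+M\e),\qquad Y_j\le P_jW\quad(j<k),\\
  h_j\le h_0\quad(j\le k),\qquad R\le\lambda_{k+1}^{-1/2}.
 \end{gathered}
 \end{equation}
 They hold strictly at $\tau=0$, by (b), (c), \eqref{e:equiv} and \eqref{e:facts}. We assume them on an initial subinterval of $[0,T]$ and show that they are strict there. By continuity they then hold on all of $[0,T]$. For small $\delta$ they imply
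 \[
  \N_k\le W,\qquad \N_j\le CP_jW,\qquad P_j\le(M\e_0)^{k-j}.
 \]

 \emph{Step 1: the inner levels stay near the origin.}
 In the units of level $j$, level $n$ generates the velocity
 \begin{equation} \label{e:vel}
  \mu^{n-j}\rho\,(\nabla^\perp G*\Theta_n)(x/\rho),\qquad\rho=\ell_n/\ell_j .
 \end{equation}
 The functions of each level lie between $0$ and $1$ and have fixed integrals. By \eqref{e:sup}, the levels $n>k$ therefore generate a speed of at most $C/\lambda_{k+1}$ in total, whatever their shape. By Lemma \ref{l:far}(2), the levels $n\le k$ generate a radial velocity of at most $Cr^2$ in $B_{b/2}$. Lemma \ref{l:support} gives $\dot R\le C/\lambda_{k+1}+CR^2\le C/\lambda_{k+1}$, and so
 \begin{equation} \label{e:R}
  R(\tau)\le C(1+\tau)/\lambda_{k+1}=o(1)\lambda_{k+1}^{-1/2}.
 \end{equation}

 \emph{Step 2: the external flows.}
 Let $j\le k$. In its own units, level $j$ satisfies the hypotheses of Proposition \ref{p:ode}, with $v$ generated by the other levels. We let $\varpi_j$ be the angular velocity that the levels $n<j$ induce at the origin. We apply Lemma \ref{l:far}(2) to $w_n$ for $n<j$, and Lemma \ref{l:far}(1) to the levels $n>j$. For $n\le k$ only $w_n$ contributes to $\Pi$. For $n>k$ we use \eqref{e:R}. In view of \eqref{e:vel}, we obtain $\zeta_j\le C\lambda_j^{-2}$ and
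 \begin{equation} \label{e:F}
  F_j\le C\sum_{n<j}\N_n+C\sum_{j<n\le k}\e_{j+1}\cdots\e_n\,\N_n+C\e_{j+1}\cdots\e_{k+1}(1+\tau)^3 .
 \end{equation}
 The three terms come from the outer levels, the inner levels up to $k$, and the remaining levels. It follows that
 \begin{equation} \label{e:F2}
  F_k\le CM\e_kW+C\e(1+\tau)^3,\qquad F_j\le\frac CMP_jW\quad(j<k).
 \end{equation}
 For the second bound we used \eqref{e:facts} and the identity $\e_{j+1}\cdots\e_nP_n=M^{j-n}P_j$. In particular $F_j\le1$. If $k\ge1$, then we also have
 \begin{equation} \label{e:frame}
  \mu\varpi_k=\varpi_{k-1}+\omega_c+O(\N_{k-1}).
 \end{equation}

 \emph{Step 3: the outer levels stay small.}
 Let $j<k$. In the time $\tau$, inequality \eqref{e:Y} for level $j$ acquires the factor $\mu^{j-k}\le1/\mu$. Since $\zeta_j+\N_j^\beta=o(1)$, we get
 \[
  \dot Y_j\le\mu^{-3/4}\sigma Y_j+\frac CMP_jW .
 \]
 Now $Y_j(0)\le M\e P_j$ and $\sigma'-\mu^{-3/4}\sigma\ge c(\mu-1)$. By Gronwall's inequality and \eqref{e:facts},
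 \[
  Y_j\le\Big(o(1)+\frac{C}{M(\mu-1)}\Big)P_jW\le\frac12P_jW ,
 \]
 once $M$ is large in terms of $\mu$. By \eqref{e:h} the width $h_j$ increases by at most $CP_j^\beta\le C(M\e_0)^{\beta(k-j)}$, which is at most $2^{j-k-1}h_0$ for large $\lambda_*$. Hence $h_j\le2^{j-k}h_0$.

 \emph{Step 4: level $k$ follows the linear flow.}
 From now on we multiply $a_k$ and $a_{k-1}$ by the common factor $\exp(3i\int_0^\tau\varpi_k)$. This removes $\varpi_k$ from \eqref{e:a}. From \eqref{e:boot}, \eqref{e:facts} and \eqref{e:F2} we have, on the subinterval in question,
 \begin{equation} \label{e:ints}
 \begin{gathered}
  \int_0^\tau(\zeta_k+\N_k^\beta)\,dt\le C\delta^\beta+o(1),\qquad
  \int_0^\tau e^{-\sigma t}(\zeta_k+\N_k^\beta)\,dt=o(1),\\
  \int_0^\tau e^{\sigma(\tau-t)}F_k\,dt\le\Big(\frac CK+o(1)\Big)Z(\tau).
 \end{gathered}
 \end{equation}
 For the second bound we used $\N_k\le CM\e e^{\sigma t}$. For the third we used $\e_k^{1/2}T=o(1)$ and
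 \[
  \int_0^\tau e^{\sigma(\tau-t)}\e(1+t)^3\,dt\le C\e e^{\sigma\tau}\le CZ(\tau)/K .
 \]
 We also have $e^{\sigma(\tau-t)}\N_k(t)\le CZ(\tau)\big(1+\frac MKe^{-\sigma t}\big)$. Duhamel's formula for \eqref{e:a}, and integration of \eqref{e:S}, now give
 \begin{align*}
  |a_k-e^{\Lambda\tau}a_k(0)|&\le C\big(\delta^\beta+1/K+o(1)\big)Z,\\
  S_k^2&\le M^2\e^2+C\big(\delta^\beta+1/K+o(1)\big)(Z+M\e)^2 .
 \end{align*}
 Given $\nu\le1/2$, we choose $K$ and $\delta$ so that
 \begin{equation} \label{e:linear}
  |a_k-e^{\Lambda\tau}a_k(0)|\le\nu Z,\qquad S_k\le\nu Z+2M\e .
 \end{equation}
 By \eqref{e:equiv} this implies $\N_k\le2C_0(Z+M\e)$. By \eqref{e:h} and \eqref{e:ints}, $h_k$ increases by at most $C\delta^\beta+o(1)$, and we choose $\delta$ so that this is at most $h_0/4$.

 All of the inequalities \eqref{e:boot} are therefore strict, and Steps 1--4 are valid on $[0,T]$. At $\tau=T$ we obtain (1) and (2), as well as conditions (b) and (c) of state $k-1$.

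 \emph{Step 5: the transfer.}
 Let $k\ge1$. It remains to prove (a) for state $k-1$. Consider \eqref{e:a} for level $k-1$, whose right side is $o(1)\e_kW$. The levels $n<k-1$ and $n>k$ contribute $o(1)\e_kW$ to $\mathfrak f$, by the first and third terms of \eqref{e:F} and by \eqref{e:facts}. By Lemma \ref{l:coupling} and \eqref{e:linear}, level $k$ contributes
 \[
  \e_k\Xi e^{\Lambda\tau}a_k(0)+O(\e_k\nu Z)+o(1)\e_kW .
 \]
 Using \eqref{e:frame}, we arrive at
 \[
  \dot a_{k-1}=\Lambda'a_{k-1}+\mu^{-1}\e_k\Xi e^{\Lambda\tau}a_k(0)+\mathcal E,\qquad \Lambda':=\frac{\Lambda+3i\omega_c}\mu ,
 \]
 where $|\mathcal E|\le\e_k(C\nu Z+o(1)W)$. Hence
 \[
 \begin{aligned}
  a_{k-1}(T)&=\frac{\e_k\Xi e^{\Lambda T}a_k(0)}{(\mu-1)\Lambda-3i\omega_c}\big(1-e^{(\Lambda'-\Lambda)T}\big)\\
  &\quad+e^{\Lambda'T}a_{k-1}(0)+\int_0^Te^{\Lambda'(T-\tau)}\mathcal E\,d\tau .
 \end{aligned}
 \]
 Note that $\operatorname{Re}\Lambda'=\sigma/\mu<\sigma'<\sigma$, so that $e^{(\Lambda'-\Lambda)T}=o(1)$. Since $|e^{\Lambda T}a_k(0)|=\delta$ and $|\omega_c|\le\mu-1$, the first term has modulus at least $c\,\e_k\delta/(\mu-1)$. The second is at most $M^2\e_k\e\,e^{\sigma'T}=o(1)\e_k$. The third is at most $C\nu\e_k\delta/(\mu-1)+o(1)\e_k$. Thus
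 \[
  |a_{k-1}(T)|\ge\e_k\Big(\frac{(c-C\nu)\delta}{\mu-1}-o(1)\Big).
 \]
 We fix $\nu$ so that $C\nu\le c/2$, and this determines $K$ and $\delta$. We then fix $\mu$ so that $c\delta/(2(\mu-1))\ge K+1$. For large $\lambda_*$ we conclude that $|a_{k-1}(T)|\ge K\e_k$.
\end{proof}

\section{Nonunique Solutions} \label{s:nonunique}
We now let the number of rings tend to infinity. In this section $\mu$ and $\lambda_*$ are the constants of Proposition \ref{p:step}, with $\lambda_*$ increased if necessary, and
\begin{equation} \label{e:data}
 \theta_0(x):=\sum_{k=0}^\infty A_k\,\bar\theta(x/\ell_k).
\end{equation}
This function is nonnegative, radial and supported in $\overline{B_1}$. For large $\lambda_*$ it belongs to $L^p$ for some $p>2/(1-\alpha)$, and so it is a stationary weak solution.

\begin{proposition} \label{p:limit}
 Assume that $(\alpha,b,\kappa)\in\mathcal P$ and $|\omega_c|\le\mu-1$, that \eqref{e:lambda} holds, and that
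 \begin{equation} \label{e:summable}
  \sum_k\mu^{-k}\log\lambda_{k}<\infty .
 \end{equation}
 Then \eqref{e:main} has a weak solution $\theta\ge0$ on $[0,\infty)$ with $\theta(0)=\theta_0$ which is not radial at a sequence of times $t_k\to0$. It satisfies $\|\theta(t)\|_{L^q}\le\|\theta_0\|_{L^q}$ for $1\le q\le\infty$.
\end{proposition}

\begin{proof}
 For each $N$ we take a solution $\theta^N$ of the form \eqref{e:sum}. At time zero, the levels $k<N$ are unperturbed, and level $N$ consists of the characteristic functions of the sets
 \[
  \big\{\varrho<\varrho_l+2K\e_{N+1}\operatorname{Re}(\mathbf e_le^{3i\phi})\big\},\qquad l=1,2 .
 \]
 These sets are nested and have areas $\pi r_l^2$. We have $a_N=K\e_{N+1}$ and $Y_N+h_N\le CK\e_{N+1}$. Taking $M\ge CK$, the solution starts in state $N$. Moreover, $\theta^N(0)$ is a rearrangement of a partial sum of \eqref{e:data}. By Proposition \ref{p:exist}, $\theta^N\ge0$ and $\|\theta^N(t)\|_{L^q}\le\|\theta_0\|_{L^q}$.

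 We apply Proposition \ref{p:step} for $k=N,N-1,\dots,0$. Its conclusions (1) and (2) hold at times
 \[
  t_k^N\le T_k:=C\sum_{j\ge k}\mu^{-j}\log\lambda_{j+1},
 \]
 and $T_k\to0$ by \eqref{e:summable}. At the time $t_k^N$, in the units of level $k$, the inner levels vanish on $\A$ and the outer levels are constant there. Let $\varphi_l$ be a smooth radial cutoff, supported in $\A$, which equals $1$ on $\{|r-r_l|\le h_0\}$ and vanishes on the other such neighborhood. In these units,
 \begin{equation} \label{e:nonradial}
  \sum_l\Big|\int\varphi_l\,e^{-3i\phi}\,\theta^N(t_k^N)\,dx\Big|=2\pi\sum_l|c_lz_l|\ge c\delta .
 \end{equation}

 The levels $j\ge k$ together generate a speed of at most $C\sum_{j\ge k}\mu^j\ell_j$, and they have $L^1$ norm at most $C\sum_{j\ge k}A_j\ell_j^2$. Both sums are finite and tend to zero with $1/k$. We argue as in Proposition \ref{p:exist} and use a diagonal subsequence. Each level then converges weakly-$*$, locally uniformly in time, the velocities converge locally uniformly, and $t_k^N\to t_k\le T_k$. The limit $\theta$ is a weak solution with the stated bounds. Its initial value is $\theta_0$, because level $k$ starts unperturbed once $N>k$. Finally, \eqref{e:nonradial} passes to the limit, so $\theta(t_k)$ is not radial.
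\end{proof}

\begin{theorem} \label{t:bounded}
 Let $0<\alpha<1$. There is a bounded, nonnegative, compactly supported radial function $\theta_0$ for which \eqref{e:main} has, besides the stationary solution, a bounded weak solution that is not radial at a sequence of times tending to zero.
\end{theorem}

\begin{proof}
 Let $\mathcal P$ consist of the triple from Lemma \ref{l:admissible}, for which $\omega_c=0$. Take $\lambda_k=\lambda$ for all $k$, where $\lambda\ge\lambda_*$ and $\lambda^\alpha>\mu$. Then $A_k=(\mu\lambda^{-\alpha})^k$ is summable, so $\theta_0$ is bounded, and Proposition \ref{p:limit} applies.
\end{proof}

\begin{theorem} \label{t:patch}
 There is $\alpha_0>0$ such that for each $0<\alpha<\alpha_0$ there is $\lambda>\sqrt3$ with the following property. Let
 \[
  D=\bigcup_{k\ge0}\lambda^{-k}\{1/\sqrt3<|x|<1\}.
 \]
 Then \eqref{e:main} with $\theta_0=\chi_D$ has, besides the stationary solution, a weak solution $0\le\theta\le1$ that is not radial at a sequence of times tending to zero.
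\end{theorem}

\begin{proof}
 The triple $(0,1/\sqrt3,1)$ is admissible, and admissibility is an open condition. We may therefore take $\mathcal P=\{(\alpha,1/\sqrt3,1):0\le\alpha\le\alpha_1\}$ for some $\alpha_1>0$. This fixes $\mu$ and $\lambda_*$ independently of $\alpha$. Let $\lambda_k=\lambda=\mu^{1/\alpha}$. Then $A_k=1$ for all $k$, and so $\theta_0=\chi_D$ almost everywhere. For all small $\alpha$ we have $\lambda\ge\lambda_*$, and by \eqref{e:center} we also have $|\omega_c|=\frac12(3^{\alpha/2}-1)\le\mu-1$. Proposition \ref{p:limit} applies.
\end{proof}

\begin{theorem} \label{t:euler}
 Let $\alpha=0$. There is a nonnegative, compactly supported radial vorticity $\theta_0$, which is bounded away from the origin and satisfies
 \[
  \theta_0(x)\le C\log\frac1{|x|}\Big(\log\log\frac1{|x|}\Big)^2\qquad\text{for small }|x|,
 \]
 with the following property. Besides the stationary solution, the unforced Euler equation has a weak solution with datum $\theta_0$ that is not radial at a sequence of times tending to zero. This solution belongs to $L^\infty(0,\infty;L^p)$ for every $p<\infty$.
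\end{theorem}

\begin{proof}
 Let $\mathcal P=\{(0,1/\sqrt3,1)\}$ and
 \[
  \log\lambda_k=\log\lambda_*\cdot\max_{0\le j\le k}\frac{\mu^j}{(j+1)^2}.
 \]
 Since $\mu\le2$, condition \eqref{e:lambda} holds. For large $k$ the maximum is attained at $j=k$, and so \eqref{e:summable} holds. The function $\theta_0$ equals $\mu^k$ on the annulus $\{\ell_k/\sqrt3<|x|<\ell_k\}$, and it vanishes off these annuli. On the $k$-th annulus, for $k\ge1$,
 \[
  \log\frac1{|x|}\ge\log\lambda_k\ge\frac{\mu^k}{(k+1)^2}.
 \]
 Thus $\log\log(1/|x|)\ge\frac k2\log\mu$ for large $k$. This gives the pointwise bound, with a constant depending on $\mu$. Hence $\theta_0\in L^p$ for all $p<\infty$, and Proposition \ref{p:limit} applies.
\end{proof}

\begin{remark}
 In each theorem there is a continuum of solutions with the same datum. Indeed, \eqref{e:nonradial} shows that the rotations of $\theta$ by angles in $[0,2\pi/3)$ are distinct. One may also follow the stationary solution up to any given time and then leave it.
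\end{remark}

We end with some questions that our argument does not answer.
\begin{itemize}
 \item Do bounded solutions of the SQG equation fail to be unique? For $\alpha=1$ both terms of \eqref{e:2ndvar} diverge.
 \item Can the datum be a patch for every $0<\alpha<1$?
 \item Does the nonradial solution of Theorem \ref{t:patch} take only the values $0$ and $1$?
 \item For the Euler equation, where is the threshold between the class of \cite{Y95} and the growth in Theorem \ref{t:euler}?
\end{itemize}

\begin{lemma} \label{l:beta}
 Let $0\le\alpha<1$, and let $B$ be the Beta function. Then
 \[
  \frac14<\gamma_1(1,1)-\gamma_3(1,1)=\frac{2^{4-\alpha}}{3\pi}B\Big(\frac{3-\alpha}2,\frac52\Big)<\frac38 .
 \]
\end{lemma}

\begin{proof}
 Let $d(\phi)=2\sin(\phi/2)$, so that $d'=\sin\phi/d$. The function $\cos\phi-\cos3\phi$ is the derivative of $\frac43\sin^3\phi$. An integration by parts gives
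 \[
  \gamma_1(1,1)-\gamma_3(1,1)=\frac2{3\pi}\int_0^{2\pi}\frac{\sin^4\phi}{d^{\,2+\alpha}}\,d\phi=:I(\alpha),
 \]
 which is the stated Beta integral. The function $I$ is convex on $[0,1]$, with $I(0)=1/3$ and $I(1)=16/(15\pi)$. Both values are less than $3/8$, and the upper bound follows.

 Since $I(0)=1/3$, the measure $\frac2\pi d^{-2}\sin^4\phi\,d\phi$ has total mass one. The mean of $d^2$ for this measure is $3/2$. By Jensen's inequality,
 \[
  I(\alpha)\ge\frac13\Big(\frac32\Big)^{-\alpha/2}\ge\frac13\sqrt{\frac23}>\frac14 . \qedhere
 \]
\end{proof}

\end{document}
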